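\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\fE}{\mathfrak E}
\newcommand{\g}{\mathfrak g}
\newcommand{\hG}{\widehat G}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\sv}{\mathsf v}
\newcommand{\bt}{\mathbf t}

\begin{document}
\title{Yangians and the helices of the small quantum cohomology of cominuscule varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
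Cotti, Dubrovin and Guzzetti proved their refined Dubrovin conjecture for Grassmannians, and for projective spaces they identified the exceptional collections that occur along the small quantum locus. We identify these collections for every cominuscule variety, at every point of the locus and for every admissible line. They are strong collections of homogeneous vector bundles, and their nonzero Hom spaces are simple Yangian modules. They belong to a family of collections with the same properties, indexed by an Artin group, which lifts the quantum Satake correspondence to the derived category. Consequently every nonzero entry of every Stokes matrix along the locus is, with an explicit sign, the dimension of a simple Yangian module. We also show that strongness fails for the flag threefold.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the refinement of Dubrovin's conjecture \cite{Du} formulated by Cotti, Dubrovin and Guzzetti \cite{CDG}. Let $X$ be a Fano variety of dimension $d$ with semisimple quantum cohomology. The qualitative part of the conjecture asks for a full exceptional collection in $\mathcal D^b(X)$. The quantitative part concerns the system
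\begin{equation}\label{ode}
\frac{dZ}{dz}=\Big(\cU+\frac{\mu}{z}\Big)Z,
\end{equation}
where $\cU$ is quantum multiplication by the Euler field and $\mu$ is the grading operator.

At $z=0$ this system has the topological solution $Z_{\rm top}=\Theta_{\rm top}z^\mu z^{c_1(X)}$. Let $f_j$ be the normalized idempotents, which are defined up to sign, and let $u_j$ be the corresponding eigenvalues of $\cU$. An admissible line of slope $\phi$ determines a solution $Z_{\rm right}$ whose $j$-th column is asymptotic to $e^{zu_j}f_j$ for $\phi-\pi\le\arg z\le\phi$. The central connection matrix is defined by $Z_{\rm right}=Z_{\rm top}C$, and the Stokes matrix $S$ compares $Z_{\rm right}$ with the solution on the next half-plane. Put
\[
\mathsf D(E)=\frac{i^{\bar d}}{(2\pi)^{d/2}}\,\widehat\Gamma^-_X\cup e^{-\pi ic_1(X)}\cup\Ch(E),\qquad \bar d=d\bmod 2,
\]
in the notation of \cite[\S5.3]{CDG}. We say that a full exceptional collection $(E_j)$ \emph{realizes} the monodromy data if, in the lexicographical order and for suitable signs of the $f_j$, the columns of $C$ are the classes $\mathsf D(E_j)$ and $(S^{-1})_{jk}=\chi(E_j,E_k)$. The conjecture predicts such a collection. This prediction is equivalent to $\Gamma$-conjecture II of \cite{GGI}.

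The main theorem of \cite{CDG} proves the conjecture for Grassmannians and studies the ``geography'' of the collections that occur on the small quantum locus $H^2(X,\C)$. For projective spaces these collections are listed. For general Grassmannians they are located only in the mutation orbit of Kapranov's collection. This does not tell us whether the objects are sheaves, or what their $\Ext$ groups are. The authors also point out in \cite[\S7.5]{CDG} that the Satake correspondence lacks a counterpart for exceptional collections, as opposed to their classes in $K_0$. We settle both questions for all cominuscule varieties.

\subsection{Results on helices}
Let $X=G/P$ be a Grassmannian, a quadric of dimension at least $3$, a spinor variety, a Lagrangian Grassmannian, the Cayley plane or the Freudenthal variety. Here $G$ is simple and simply connected, with Lie algebra $\g$, and $P$ is cominuscule. Let $H=c_1(\cO(1))$ be the ample generator, and write $c_1(X)=hH$. The index $h$ is the dual Coxeter number of $\g$.

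We attach to $X$ a simply connected, simply laced group $\hG$ with set of nodes $I$, a minuscule node $p$, a diagram automorphism $\tau$ of order $r$, and two subsets $I_0,I_1\subset I$.
\begin{itemize}
\item If $G$ is simply laced, then $\hG=G$, $r=1$, and $p$ is the node of $H^0(\cO(1))$. The sets $I_0$ and $I_1$ consist of the nodes at even and at odd distance from $p$.
\item If $X=LG(n,2n)$, then $\hG$ has type $D_{n+1}$, $r=2$, $p=n$, $I_0=\{n,n-2,\dots\}$ and $I_1=\{n-1,n-3,\dots\}$.
\item If $X=Q^{2n-1}$, then $\hG$ has type $A_{2n-1}$, $r=2$, $p=1$, $I_0=\{\text{odd }i<n\}\cup\{\text{even }i>n\}$ and $I_1=\{n\}$.
\end{itemize}
Define $I_m$ for all $m\in\Z$ by $I_{m+2}=\tau(I_m)$. Let $W$ be the Weyl group of $\hG$, let $W_p=\langle s_i:i\ne p\rangle$, and let $W^p$ be the set of minimal representatives of $W/W_p$, with the Bruhat order. Let $\cB=\langle\sigma_i\rangle$ be the Artin group of $W$, and let $\sigma_w$ be the positive lift of $w\in W$. Set
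\[
\beta_0=1,\qquad \beta_{m+1}=\beta_m\prod_{i\in I_m}\sigma_i\quad(m\in\Z),\qquad\gamma=\beta_{2r}.
\]

\begin{thm}\label{A}
There are homogeneous vector bundles $E_b$ on $X$, for $b\in\cB$, with $E_1=\cO$ and $E_{\gamma b}=E_b(1)$, such that every family $\fE(b)=(E_{b\sigma_u})_{u\in W^p}$ has the following properties.
\begin{enumerate}
\item It is a full strong exceptional collection, in any order refining the Bruhat order.
\item $\Hom(E_{b\sigma_u},E_{b\sigma_w})$ is a simple module over the Yangian $Y(\g)$ if $u\le w$, and is zero otherwise.
\item Its helix is geometric: $\Ext^{>0}(E,F\otimes\omega_X^{-k})=0$ for $E,F\in\fE(b)$ and $k\ge0$.
\item $\fE(b\sigma_i)$ is obtained from $\fE(b)$, up to shifts, by right mutation of all the pairs $(E_{b\sigma_u},E_{b\sigma_i\sigma_u})$ with $u<s_iu$ in $W^p$.
\end{enumerate}
\end{thm}

The construction is explicit. For $k\gg0$, the space $H^0(E_b(k))$ is the simple Yangian module whose class is a principal minor of a given product of elementary matrices.

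\subsection{Results on the small quantum locus}

\begin{thm}\label{B}
Let $X$ be cominuscule, let $t\in\C$, and let $\phi$ be the slope of a line admissible at $tH$. The monodromy data at $tH$ are realized by
\[
\fE(\beta_m),\qquad m=\Big\lceil r\Big(h-1-\frac{h\phi+\operatorname{Im}t}{\pi}\Big)\Big\rceil .
\]
In particular they are realized by a strong collection of vector bundles.
\end{thm}

For $\mathbb P^2$, the values $m=2,1,0$ give $(\cO(1),\cO(2),\cO(3))$, $(\cO(1),\mathcal T,\cO(2))$ and $(\cO,\cO(1),\cO(2))$, in agreement with \cite{CDG}.

\begin{cor}\label{C}
Index the Stokes matrix of Theorem \ref{B} by $W^p$. Then $S_{uw}\ne0$ if and only if $u\le w$. In that case $(-1)^{\ell(w)-\ell(u)}S_{uw}$ is the dimension of a simple $Y(\g)$-module. Bundles with equal canonical coordinates are completely orthogonal. Increasing $h\phi+\operatorname{Im}t$ by $2\pi$ twists the collection by $\cO(-1)$ and leaves $S$ unchanged.
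\end{cor}

One would like the last assertion of Theorem \ref{B} to hold for every $G/P$. It does not.

\begin{prop}\label{D}
The flag threefold $SL_3/B$ has a semisimple point on its small quantum locus, and an admissible line there, whose monodromy data are not realized by any strong exceptional collection.
\end{prop}

We do not know whether the objects can be taken to be vector bundles for every $G/P$.

\subsection{Known results}
\begin{enumerate}
\item The conjecture is proved for Grassmannians in \cite{GGI,CDG}, with an equivariant version in \cite{CV}. It is proved for quadrics in \cite{HK}, and for $LG(2,4)$ also in \cite{Sh}. Recent cases include del Pezzo surfaces \cite{HKLS} and Milnor hypersurfaces \cite{HKLS2}. Like \cite{HKLS}, we start from $\Gamma$-conjecture I, which Chow \cite{Cho} proved for all $G/P$.
\item Exceptional collections on homogeneous spaces are constructed in \cite{Ka,FM,KP,Fo,SvdK}. Catanese conjectured that there is a strong one ordered by the Bruhat order, see \cite{Boe}. For projective spaces and odd quadrics, all mutations of the standard collection are strong collections of bundles by Bondal and Polishchuk \cite{BP}. That theory needs collections of length $d+1$, or mutations of whole blocks \cite{BS}. The contribution here is the control of the objects and their morphisms on a whole orbit of $\cB$, and in each chamber of the small locus.
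\item The quantum Satake correspondence is due to Golyshev and Manivel \cite{GM}; see also \cite{LT}. Guest and Ho \cite{GH} described Stokes data of this kind by Steinberg's cross-section, and Lemma \ref{normal} is a version of their description. That Stokes multipliers obey the functional relations of quantum affine algebras is the idea of the ODE/IM correspondence, see \cite{MRV}.
\item Our main input from representation theory is the work of Kashiwara, Kim, Oh and Park \cite{K1,K2,K3}, which extends \cite{HL}.
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{s2} expresses certain simple Yangian modules as minors. Section \ref{s3} turns these modules into bundles and proves Theorem \ref{A}. Section \ref{s4} proves Theorem \ref{B} and Corollary \ref{C}, and Section \ref{s5} proves Proposition \ref{D}.

\section{Braid group symmetries of Yangian modules}\label{s2}

\subsection{Notations and preliminaries}
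Write $\sigma=\sigma_p$, $\cB_p=\langle\sigma_i:i\neq p\rangle$ and $\Delta=\sigma_{w_0}$, so that $\sigma_i\Delta=\Delta\sigma_{i^*}$. For $a,b\in\cB$, write $a\le b$ if $a^{-1}b$ is a positive braid. We have $\sigma\le\gamma$ and $\gamma\in\sigma\cB_p$. We also have $\beta_{m+rh}=\beta_m\Delta$; this is standard, and it follows from Lemma \ref{walls} by making a half-turn. Hence $\gamma^h=\Delta^2$ is central, and every $b$ satisfies $\gamma^j\le b$ for $j\ll0$.

Let $V$ be the minuscule $\hG$-module of highest weight $\omega=\omega_p$. Let $\sv$ be a highest vector and $\sv^*$ the dual coordinate.

\begin{lemma}\label{coset}
The cosets $b\sigma_i\sigma_u\cB_p$, $u\in W^p$, are obtained from the cosets $b\sigma_u\cB_p$ as follows. For each $u<s_iu$ in $W^p$, the pair $(b\sigma_u\cB_p,\,b\sigma_{s_iu}\cB_p)$ has the form $(x\cB_p,x\sigma\cB_p)$, and it is replaced by $(x\sigma\cB_p,x\sigma^2\cB_p)$. The other cosets do not change.
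\end{lemma}
\begin{proof}
If $\langle u\omega,\alpha_i\rangle=0$, then $s_iu=us_j$ with $j\ne p$, and so $\sigma_i\sigma_u=\sigma_u\sigma_j$. The remaining elements of $W^p$ come in pairs $u<s_iu$ with $\langle u\omega,\alpha_i\rangle=1$. The group $W_p$ is transitive on the roots $\alpha$ with $\langle\omega,\alpha\rangle=1$, so some $w\in uW_p$ satisfies $w\alpha_p=\alpha_i$. Then $\sigma_i\sigma_w=\sigma_w\sigma$, and we take $x=b\sigma_w$.
\end{proof}

The Yangian $Y=Y(\g)$ is a Hopf algebra containing $U(\g)$. The nodes of $\g$ are the $\tau$-orbits in $I$. For $i\in I_m$, let $L_{i,m}$ be the fundamental $Y$-module attached to the orbit of $i$, with spectral parameter $\pm m\hbar/2$. The sign is fixed once and for all to match Theorem \ref{kkop}(a). These parameters form the lattice of a Q-datum \cite{FO}.

Let $R=\Z[\,[L_{i,m}]\,]$ be the Grothendieck ring of the tensor Serre category generated by these modules. By \cite{GTL}, the ring $R$ with its basis of simple classes is the Grothendieck ring of the Hernandez--Leclerc category of the quantum affine algebra of $\g$. We transfer only statements about this based ring.

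A finite-dimensional module $M$ has duals $M^*$ and ${}^*M$, with
\[
\Hom_Y(A\otimes M,A')=\Hom_Y(A,A'\otimes M^*),\qquad \Hom_Y(M\otimes A,A')=\Hom_Y(A,{}^*M\otimes A').
\]
The two duals of $L_{i,m}$ are $L_{i^*,m\pm rh}$ \cite{CP}. Replacing the coproduct by its opposite if necessary, we assume that $L_{i,m}^*=L_{i^*,m+rh}$.

\begin{thm}[\cite{K1,K2,K3}]\label{kkop}
The group $\cB$ acts on $R$ by ring automorphisms $T_b$, and there are $y_i\in R$ such that the elements $y_{b,i}=T_b(y_i)$ have the following properties.
\begin{enumerate}
\item[(a)] $y_{\beta_m,i}=[L_{i,m}]$ for $i\in I_m$, and $y_{b,i}^*=y_{b\sigma_i,i}=y_{b\Delta,i^*}$.
\item[(b)] If $i\ne j$ are not adjacent, then $y_{\sigma_i,j}=y_j$. If they are adjacent, then $y_{\sigma_i\sigma_j,i}=y_j$ and $y_{\sigma_i,j}+y_{\sigma_j,i}=y_iy_j$.
\end{enumerate}
Given $a\in\cB$ and a word $(i_1,\dots,i_l)$, put $y^{(k)}=y_{a\sigma_{i_1}\cdots\sigma_{i_{k-1}},i_k}$.
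\begin{enumerate}
\item[(c)] The $y^{(k)}$ are algebraically independent, and the ring they generate is spanned by simple classes.
\item[(d)] There are simple classes $M_j[k,k']$, for $j\in I$. Each depends only on the largest subinterval of $[k,k']$ that begins and ends with the letter $j$, and equals $1$ if there is none. They satisfy $M_{i_k}[k,k]=y^{(k)}$ and, for $k<k'$ with $i_k=i_{k'}=i$,
\[
M_i[k+1,k']\,M_i[k,k'-1]=M_i[k,k']\,M_i[k+1,k'-1]+\prod_{j\sim i}M_j[k,k'].
\]
For the words leading from $\beta_m$ to $\beta_{m'}$ through the sets $I_m,\dots,I_{m'-1}$, they are the classes of the Kirillov--Reshetikhin modules.
\item[(e)] Suppose the word is a reduced word of $w_0$, and let $N\subset\hG$ be the maximal unipotent subgroup. The homomorphism $\Z[N]\to R$ sending the $k$-th dual root vector to $y^{(k)}$ sends the dual canonical basis to simple classes.
\end{enumerate}
\end{thm}

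In the cited papers, $(y_i)$ is the duality datum of a Q-datum, and the $y^{(k)}$ are the affine cuspidal modules of its reflection by $a$. Parts (a) and (b) come from the formulas for the braid symmetries at $q=1$. Parts (c) and (d) are the main results (ii) and (i) of \cite{K3}. Part (e) says that the duality functor preserves simple modules \cite{K1}.

\subsection{Minors}
Let $\mathsf s_i(y)\in\hG$ be the image of $\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$ in the $i$-th root subgroup $SL_2$. These are the usual coordinates on Bott--Samelson cells, cf.\ \cite{SW}. The elements $\mathsf s_i(0)$ define lifts $\dot w$ of $w\in W$. For adjacent $i,j$,
\[
\mathsf s_i(y)\,\mathsf s_j(y')\,\mathsf s_i(y'')=\mathsf s_j(y'')\,\mathsf s_i(yy''-y')\,\mathsf s_j(y).
\]
By (b), the rules $g_1=1$ and $g_{b\sigma_i}=g_b\,\mathsf s_i(y_{b,i})$ therefore define $g_b\in\hG(R)$ for all $b\in\cB$. Put
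\[
g(a,b)=g_a^{-1}g_b,\qquad m(a,b)=\sv^*g(a,b)\sv,\qquad y_b=y_{b,p}.
\]
The vector $g_b\sv$ and the covector $\sv^*g_b^{-1}$ depend only on $b\cB_p$. A computation in $SL_2$ gives
\begin{equation}\label{three}
g_b\sv+g_{b\sigma^2}\sv=y_{b\sigma}\,g_{b\sigma}\sv,\qquad
\sv^*g_b^{-1}+\sv^*g_{b\sigma^2}^{-1}=y_b\,\sv^*g_{b\sigma}^{-1}.
\end{equation}
For $a\le b$, let $R(a,b)$ be the ring of part (c) for a positive word from $a$ to $b$. Braid moves show that it does not depend on the word. It contains the entries of $g(a,b)$.

\begin{lemma}\label{simple}
If $a\le b$, then $m(a,b)$ is a simple class. For $u\in W^p$ and $w\in W$, the element $m(a\sigma_u,a\sigma_w)$ is a simple class if $u\le w$, and is zero otherwise.
\end{lemma}
\begin{proof}
Consider the principal minors of $\mathsf s_{i_k}(y^{(k)})\cdots\mathsf s_{i_{k'}}(y^{(k')})$. They have the initial values of (d), and by \cite[Theorem 1.17]{FZ} they satisfy the same recursion. So they equal the $M_j[k,k']$. This proves the first claim.

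Write $g(a,a\Delta)=n\dot w_0$ with $n\in N(R)$. We have $g(a,a\sigma_w)=n_w\dot w$, where $n_w\in N\cap\dot wN_-\dot w^{-1}$ and $n\in n_w\dot wN\dot w^{-1}$. Hence
\begin{equation}\label{frame}
g(a,a\sigma_w)\sv=n\dot w\sv,\qquad \sv^*g(a,a\sigma_u)^{-1}=\sv^*\dot u^{-1},\qquad m(a\sigma_u,a\sigma_w)=\sv^*\dot u^{-1}n\dot w\sv .
\end{equation}
The same formulas hold in every fundamental representation. They show that $y^{(k)}$ is the value at $n$ of the $k$-th dual root vector, which is the minor attached to two consecutive prefixes of the reduced word \cite{GLS}. So the homomorphism of (e) is evaluation at $n$. The minor in \eqref{frame} is a nonzero function on $N$ exactly when $u\le w$, and it then belongs to the dual canonical basis \cite{GLS}.
\end{proof}

For $a\le b$, let $M(a,b)$ be the simple $Y$-module of class $m(a,b)$. Put $L_b=M(b,b\sigma)$. Thus $[L_b]=y_b$ and $L_b^*=L_{b\sigma}$.

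\begin{lemma}\label{maps}
There are nonzero $Y$-linear maps
\[
L_a\otimes M(a\sigma,b)\to M(a,b)\quad(a\sigma\le b),\qquad M(a,b)\otimes L_b\to M(a,b\sigma)\quad(a\le b),
\]
and they are unique up to scalars. For $a\sigma\le b$, any two $Y$-linear maps $L_a\otimes M(a\sigma,b)\otimes L_b\to M(a,b\sigma)$ are proportional.
\end{lemma}
\begin{proof}
The shape of $\mathsf s_p(y_a)$ gives $y_am(a\sigma,b)-m(a,b)\in R(a\sigma,b)$. Since $y_a$ is transcendental over this ring, $m(a,b)\notin R(a\sigma,b)$. By (c), $M(a,b)$ occurs exactly once in $L_a\otimes M(a\sigma,b)$, and every other composition factor $A$ has its class in $R(a\sigma,b)$.

Suppose such an $A$ were a quotient. Then $L_a$ would embed in $A\otimes M(a\sigma,b)^*$. By (a), the class of this product lies in $R(a\sigma,b\Delta)$. By (c), so would $y_a$, contrary to algebraic independence. Therefore $M(a,b)$ is a quotient. The second map is obtained symmetrically, using ${}^*M(a,b)\otimes A$ and the ring $R(a\Delta^{-1},b)$.

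Finally, $y_am(a\sigma,b)y_b-m(a,b\sigma)$ lies in $R(a,b)+R(a\sigma,b\sigma)$, and $m(a,b\sigma)$ lies in neither ring. So $M(a,b\sigma)$ occurs exactly once in the triple product.
\end{proof}

\section{Helices on cominuscule varieties}\label{s3}

\subsection{Construction of the bundles}
Let $V_\varpi=H^0(X,\cO(1))$. By (d), $M(\gamma^j,\gamma^{j+k})$ is a Kirillov--Reshetikhin module at the cominuscule node of $\g$. Its restriction to $\g$ is therefore the irreducible module $V_{k\varpi}$ \cite{Cha}. Identify each $L_{\gamma^j}$ with $V_\varpi$ as a $\g$-module, and set
\[
\Gamma(b)=\bigoplus_{j:\ \gamma^j\le b}M(\gamma^j,b),
\]
with the $j$-th summand in degree $-j$. Since $\gamma\in\sigma\cB_p$, Lemma \ref{maps} gives surjections
\begin{equation}\label{act}
L_{\gamma^j}\otimes M(\gamma^{j+1},b)\to M(\gamma^j,b).
\end{equation}
They make $\Gamma(b)$ a finitely generated graded module over the tensor algebra of $V_\varpi$. Rescaling them does not change its isomorphism class.

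Let $K$ be the kernel of $L_{\gamma^j}\otimes L_{\gamma^{j+1}}\to M(\gamma^j,\gamma^{j+2})=V_{2\varpi}$. The class of $K\otimes M(\gamma^{j+2},b)$ lies in $R(\gamma^j\sigma,b)$, so this module maps to zero in $M(\gamma^j,b)$. By Kostant's theorem, $K$ generates the relations of the coordinate ring $\bigoplus_kV_{k\varpi}$. Thus $\Gamma(b)$ is a $G$-equivariant module over that ring.

We define $E_b$ to be the associated sheaf on $X$. It is nonzero and equivariant, hence a vector bundle. It depends only on $b\cB_p$. The module $\Gamma(\gamma^j)$ is free of rank one, so $E_{\gamma^j}=\cO(j)$. By (a), $T_\gamma$ is a shift of the spectral parameter, so it is induced by a Hopf automorphism of $Y$ fixing $\g$. As $m(\gamma a,\gamma b)=T_\gamma m(a,b)$, the uniqueness of \eqref{act} gives $E_{\gamma b}=E_b(1)$.

\begin{lemma}\label{seq}
For every $b$ there is an exact sequence
\[
0\to E_b\to E_{b\sigma}\otimes L_b^*\to E_{b\sigma^2}\to0,
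\]
induced by maps that are $Y$-linear in each large degree. The adjoint map $E_b\otimes L_b\to E_{b\sigma}$ is surjective.
\end{lemma}
\begin{proof}
Lemma \ref{maps} gives surjections $M(\gamma^j,b\sigma)\otimes L_{b\sigma}\to M(\gamma^j,b\sigma^2)$. They commute with \eqref{act} up to nonzero scalars, which we remove by rescaling one degree at a time. By \eqref{three}, the kernel has components $M(\gamma^j,b)$. It is finitely generated, so its structure maps are nonzero for $j\ll0$. They are $Y$-linear, hence multiples of \eqref{act}. This gives the sequence. In each large degree the adjoint map is a nonzero map to a simple module, so it is surjective.
\end{proof}

\subsection{Computation of the $\Ext$ groups}
By Serre's theorem, a morphism $E_a\to E_b$ is a family of linear maps $M(\gamma^j,a)\to M(\gamma^j,b)$, for $j\ll0$, commuting with \eqref{act}. Give $\Hom_\C(A,A')$ the module structure of ${}^*A\otimes A'$. Then $\varphi\mapsto{\rm id}_L\otimes\varphi$ is $Y$-linear for any module $L$, and so is composition with a $Y$-linear map. The commutation conditions therefore cut out a submodule, and $\Hom(E_a,E_b)$ becomes a $Y$-module with class in $R$.

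Evaluation on the generator of $\Gamma(\gamma^j)$ gives an isomorphism of $Y$-modules
\begin{equation}\label{base}
\Hom(E_{\gamma^j},E_b)=M(\gamma^j,b)\qquad(j\ll0).
\end{equation}
Lemma \ref{seq} gives long exact sequences
\begin{equation}\label{les}
0\to\Hom(E_{x\sigma^2},E_b)\to L_x\otimes\Hom(E_{x\sigma},E_b)\xrightarrow{\ \rho\ }\Hom(E_x,E_b)\to\Ext^1(E_{x\sigma^2},E_b)\to\cdots
\end{equation}
in which the maps between $\Hom$ spaces are $Y$-linear.

\begin{prop}\label{ext}
Suppose that $x\le b$, or that $x^{-1}b=\sigma_u^{-1}\sigma_w$ with $u\in W^p$ and $w\in W$. Then
\begin{equation}\label{good}
\Ext^{>0}(E_x,E_b)=0\qquad\text{and}\qquad[\Hom(E_x,E_b)]=m(x,b).
\end{equation}
\end{prop}
\begin{proof}
Fix $b$. Call $a\in\cB$ \emph{acyclic} if the vanishing in \eqref{good} holds for all $x=a\sigma_u$ with $u\in W^p$. Call it \emph{good} if both assertions hold for these $x$.

\emph{Step 1: for any $a$, the element $a\Delta^{-2k}$ is good for $k\gg0$.}
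For every $a'$, the covectors $\sv^*g_{a'\sigma_u}^{-1}$ form a basis, by \eqref{frame}. So there is a unique $\eta_{a'}\in V\otimes R$ with
\[
\sv^*g_{a'\sigma_u}^{-1}\eta_{a'}=[\Hom(E_{a'\sigma_u},E_b)]\qquad(u\in W^p).
\]
If $a'$ and $a'\sigma_i$ are both acyclic, then Lemma \ref{coset}, \eqref{three} and \eqref{les} give $\eta_{a'}=\eta_{a'\sigma_i}$.

Fix paths in the Cayley graph of $\cB$ from $1$ to $\gamma$ and from $1$ to $a$. By Serre vanishing, their left translates by $\gamma^j$ consist of acyclic elements for all $j\ll0$. Hence $\eta_{\gamma^j}=\eta_{\gamma^ja}=\eta$ is independent of $j\ll0$. By \eqref{base}, we have $\sv^*g_{\gamma^j}^{-1}(\eta-g_b\sv)=0$ for all $j\ll0$.

Choose such a $j$, so negative that $\xi=g_{\gamma^j}^{-1}(\eta-g_b\sv)$ involves only variables $[L_{i,m}]$ with $m\ge2rj$. The equation for $j-h$ reads
\[
\sv^*n_1\dot w_0n_2\dot w_0\,\xi=0,
\]
where $n_1,n_2$ are independent generic elements of $N$, in variables with $m<2rj$. Specialize $n_2$ to $1$. The covectors $\sv^*n_1$ span $V^*$, so $\xi=0$. Thus $\eta=g_b\sv$, and $\gamma^{-hk}a=a\Delta^{-2k}$ is good.

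\emph{Step 2: let $a$ be good. Assume that $a\Delta\le b$, or that $a=b\sigma_w^{-1}$ with $s_iw<w$. Then $a\sigma_i$ is good.}
By Lemma \ref{coset}, we need only treat $x\sigma^2$, where $x\in a\sigma_u\cB_p$, $x\sigma\in a\sigma_{s_iu}\cB_p$ and $u<s_iu$ in $W^p$. By \eqref{three} and \eqref{les}, it suffices to show that $\rho$ is surjective.

By Lemma \ref{simple}, the target of $\rho$ is zero or simple. Suppose it is simple. Then $\Hom(E_{x\sigma},E_b)\ne0$, by the same lemma. In the first case this is because $a\sigma_{s_iu}\le b$. In the second case, $u\le w$ and $s_iw<w$ imply $s_iu\le w$. Since $E_x\otimes L_x\to E_{x\sigma}$ is surjective, $\rho$ is nonzero. Hence it is surjective.

\emph{Step 3.}
Let $a\Delta\le b$. Following a positive word from $a\Delta^{-2k}$ to $a$, we find that $a$ is good. For $x\le b$, the choice $a=x\Delta^{-1}$ gives \eqref{good}. In particular $b\sigma_{w_0}^{-1}$ is good, and descending induction on $\ell(w)$ shows that every $b\sigma_w^{-1}$ is good.
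\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We have $m(x,x)=1$. So Proposition \ref{ext} and Lemma \ref{simple} show that $\fE(b)$ is a strong exceptional collection satisfying (2). By Lemmas \ref{coset} and \ref{seq}, the admissible subcategory it generates does not depend on $b$. This subcategory contains every $\cO(j)$, so its orthogonal is zero. This proves (1).

For $k\ge1$ we have $E_{b\sigma_w}\otimes\omega_X^{-k}=E_{b\Delta^{2k}\sigma_w}$ and $b\sigma_u\le b\Delta^{2k}\sigma_w$, which gives (3).

The map $L_x\to\Hom(E_x,E_{x\sigma})$ from Lemma \ref{seq} is a nonzero map of simple modules, hence an isomorphism. So the sequence of that lemma is the mutation sequence, and (4) follows from Lemma \ref{coset}.
\end{proof}

\section{Monodromy data along the small quantum locus}\label{s4}

\subsection{The quantum Satake correspondence}
Let $T\subset G$ be a maximal torus, with Lie algebra $\mathfrak t$ and Weyl group $W_G$. The fixed subalgebra $\hg^\tau$ is Langlands dual to $\g$, and $V$ restricts to a minuscule module of $\hg^\tau$. Its weights $\nu$ index the Schubert classes $\xi_\nu$ of $X$. Identify $\mathfrak t$ with the Cartan subalgebra of $\hg^\tau$ so that these weights become the weights $W_G\varpi$ of $\cO(1)$ at the fixed points.

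With equivariant parameter $\lambda\in\mathfrak t$, the quantum Chevalley formula \cite{Mi} reads
\[
H*\xi_\nu=\nu(\lambda)\xi_\nu+\sum_\alpha r_\alpha\,\xi_{\nu-\alpha}+q\,\xi_{\nu+\vartheta}.
\]
Here $\alpha$ runs over the simple roots of $\hg^\tau$, and $r_\alpha\in\{1,2\}$ depends only on $\alpha$. The root $\vartheta$ is the highest short root, and terms not indexed by weights are omitted. Conjugation by a torus element removes the $r_\alpha$. We obtain an identification of the cohomology with $V$ under which
\begin{equation}\label{chev}
H*=f+\lambda+qe,\qquad [\mu,f]=f,\quad[\mu,e]=(1-h)e,\quad\tau(e)=(-1)^{r-1}e .
\end{equation}
Here $f$ is the standard principal nilpotent, $f,\lambda,\mu\in\hg^\tau$, and $e\in\hg$.

For $r=1$ this is in \cite{GM,LT}. For $r=2$, take for $e$ a highest vector of the $\hg^\tau$-module $\hg^{-\tau}$. It has weight $\vartheta$ and commutes with the raising operators of $\hg^\tau$. This forces its matrix entries $\xi_\nu\mapsto\xi_{\nu+\vartheta}$ to be equal, as required.

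Let $\cU=h(f+e)$, the operator of \eqref{ode} at $t=0$. We use the following form of $\Gamma$-conjecture I, translated into the present conventions by \cite[\S5.6]{CDG}.

\begin{thm}[\cite{CL}, {\cite[\S1.2]{Cho}}]\label{gammaI}
For any $G/P$, the spectral radius $u_0$ of $\cU$ at $t=0$ is a simple eigenvalue. Along $\arg z=\pi$ we have $Z_{\rm top}(z)\mathsf D(\cO)=O(|z|^ke^{-u_0|z|})$ for some $k$.
\end{thm}

\begin{lemma}\label{walls}
The element $\cU\in\hg$ is regular semisimple. Let $T'$ be its centralizer in $\hG$, and put $\theta_m=\frac\pi h+\frac{m\pi}{rh}$.
\begin{enumerate}
\item For $\theta_{m-1}<\theta<\theta_m$, the roots $\alpha$ with $\operatorname{Re}(e^{-i\theta}\alpha(\cU))>0$ define a Borel subgroup $B'_m\supset T'$. The pair $(B'_m,B'_{m+1})$ is in relative position $\prod_{i\in I_m}s_i$.
\item The line of $V$ fixed by $B_0'$ is the eigenline of $u_0$.
\item The weight lines of $T'$ in $V$ are spanned by the idempotents of the quantum product.
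\end{enumerate}
\end{lemma}
\begin{proof}
For $r=1$, the element $\cU$ is a regular eigenvector of a Coxeter element, with eigenvalue $e^{2\pi i/h}$ \cite{Ko}. The real part of $e^{-i\theta}\cU$ therefore turns in the Coxeter plane. It crosses walls of types $I_0$ and $I_1$ alternately, at intervals of $\pi/h$.

For $r=2$ we use the vector representation of $\hg$. In type $D_{n+1}$, $\cU$ is a cyclic matrix, and its eigenvalues form a regular $(2n+2)$-gon. In type $A_{2n-1}$, they form a regular $(2n-1)$-gon together with its centre. Order the real parts of the eigenvalues as the polygon turns. One finds walls of types $I_0,I_1,\tau I_0,I_1,\dots$, at intervals of $\pi/2h$.

This proves (1) up to a translation of $\theta$. The highest weight line of $V$ changes exactly at the walls whose type contains $p$, and these are $2\pi/h$ apart. Near $\theta=0$ it is the eigenline of $u_0$. The spectrum of $\cU$ on $V$ is stable under complex conjugation, so the two nearest such walls are $\pm\pi/h$. This fixes the translation and proves (2).

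For generic $\lambda$, the operator $f+\lambda+e$ has simple spectrum on $V$. Its centralizer in $\hg$ then commutes with all quantum multiplications. Letting $\lambda\to0$, we see that $T'$ commutes with them too. So its weight lines are ideals, which proves (3).
\end{proof}

\subsection{Stokes flags}
For small $\lambda$, the equation $w\,\partial_wF=(f+\lambda+we)F$ is nonresonant. It has a unique solution $P(w)w^{f+\lambda}$ with $P:\C\to\hG$ holomorphic and $P(0)=1$. By \eqref{chev}, the function
\[
Z(z)=z^\mu P(z^h)z^{h(f+\lambda)}\qquad\text{solves}\qquad \frac{dZ}{dz}=\Big(\cU+\frac{\mu+h\lambda}z\Big)Z .
\]
For $\lambda=0$, \cite[Proposition 2.15]{CDG} shows that the topological solution at $tH$ is $e^{-t\mu/h}Z(ze^{t/h})$. So \emph{it suffices to prove Theorem \ref{B} for $t=0$ and all admissible $\phi\in\mathbb R$.}

From now on write $\arg z=\pi-\theta$. Consider a closed half-plane whose boundary avoids the walls. On it there is a $\hG$-valued solution
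\[
\Phi=(1+O(z^{-1}))z^\Lambda e^{z\cU},
\]
depending holomorphically on $\lambda$ \cite[\S2]{Bo}. Here $\Lambda$ is the component of $\mu+h\lambda$ in $\operatorname{Lie}T'$. For $\lambda=0$ it vanishes, because $\mu$ is antisymmetric in the basis of normalized idempotents.

For $\theta_{m-1}<\theta<\theta_m$ define
\[
B_m=\{g\in\hG:\ Z(z)gZ(z)^{-1}\text{ is bounded as }z\to\infty\text{ in the direction }\theta\}.
\]
If the half-plane contains this direction and $\Phi=ZC_\Phi$, then
\begin{equation}\label{flags}
B_m=C_\Phi B'_mC_\Phi^{-1}.
\end{equation}
So $B_m$ is a Borel subgroup that depends only on $m$ and, holomorphically, on $\lambda$. Any $rh+1$ consecutive subgroups $B_m$ are simultaneously conjugate to the corresponding $B'_m$.

Uniqueness of $P$ gives $\tau(P(w))=P(e^{2\pi i/r}w)$. Hence
\[
Z(e^{2\pi i/rh}z)=e^{2\pi i\mu/rh}\,\tau(Z(z))\,e^{2\pi i(f+\lambda)/r}.
\]
Put $A=\Ad(e^{2\pi i(f+\lambda)/r})\circ\tau$ and $\mathsf M=e^{2\pi i(f+\lambda)}$. We obtain
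\begin{equation}\label{rot}
B_{m+2}=A(B_m),\qquad A^r=\Ad\mathsf M .
\end{equation}

For $\bt\in T$, let $g_b(\bt)\in\hG$ be obtained from $g_b$ by replacing each class in $R$ with the trace of $\bt$ on it. Let $B_\pm$ be the standard opposite Borel subgroups of $\hG$. A dot denotes conjugation.

\begin{lemma}\label{normal}
There are $\kappa\in\hG$ and $\bt\in T/W_G$, continuous in small $\lambda$, such that
\begin{equation}\label{nf}
B_m=\kappa g_{\beta_m}(\bt)\cdot B_+\quad(m\in\Z),\qquad \mathsf M\in\C^*\,\kappa g_\gamma(\bt)\kappa^{-1}\quad\text{on }V.
\end{equation}
\end{lemma}
\begin{proof}
Choose $\kappa$ taking $(B_+,B_-)$ to the opposite pair $(B_0,B_{-rh})$. Put $c=\prod_{I_0}s_i\prod_{I_1}s_i$. By \eqref{flags}, we have $B_{2-rh}=\kappa\dot c\cdot B_-$ and $B_2=\kappa g\cdot B_+$, where
\[
g=\prod_{i\in I_0}\mathsf s_i(a_i)\prod_{i\in I_1}\mathsf s_i(a_i),\qquad a_i\in\C .
\]
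Also $g\cdot B_-=\dot c\cdot B_-$. So \eqref{rot} gives $\Ad(\kappa)^{-1}A\Ad(\kappa)=\Ad(gs)\tau$ for some $s\in B_+\cap B_-$.

Replacing $\kappa$ by $\kappa s'$, with $s'\in B_+\cap B_-$, rescales the $a_i$ and multiplies $s$ by $c^{-1}(s')^{-1}\tau(s')$. The twisted Coxeter element $c\tau$ has no eigenvalue $1$ \cite[\S7]{Sp}, so this expression in $s'$ is an isogeny. We can therefore arrange $s=1$, continuously in $\lambda$.

The set $I_0\cup I_1$ contains one node of each $\tau$-orbit. The characters of the fundamental $Y$-modules are unitriangular with respect to the fundamental characters of $G$, so they are coordinates on $T/W_G$. Let $\bt$ be the point with coordinates $a_i$. Then $g_{\beta_2}(\bt)=g$, $g_{\beta_4}(\bt)=g\tau(g)$, and so on in both directions.

Now \eqref{rot} gives the claim for $\mathsf M$ and for even $m$. For odd $m$, the subgroup $B_m$ is determined by its two neighbours and its positions relative to them, because the lengths of these positions add.
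\end{proof}

\subsection{Computation of the Central Connection Matrix}

\begin{proof}[Proof of Theorem \ref{B}]
\emph{Step 1: $V$ as equivariant $K$-theory.}
The vectors $g_{\sigma_u}(\bt)\sv$ form a basis of $V$, and the classes of $\fE(1)$ form a basis of $K_T(X)$. Matching them gives an isomorphism
\[
\iota_\bt:V\to K_T(X)\otimes_{R(T)}\C_\bt .
\]
By \eqref{three} and Lemmas \ref{coset} and \ref{seq}, it sends $g_b(\bt)\sv$ to $[E_b]$ for every $b$. Since $T_\gamma$ preserves characters, $g_{\gamma b}(\bt)=g_\gamma(\bt)g_b(\bt)$. So $\iota_\bt$ conjugates $g_\gamma(\bt)$ to multiplication by $\cO(1)$.

\emph{Step 2: the element $\bt$ at $\lambda=0$.}
Take $\kappa$ and $\bt$ from Lemma \ref{normal}. By the localization theorem, the target of $\iota_\bt$ is $K_0(X^\bt)_\C$. The Jordan blocks of $\cO(1)$ on it have size at most $\dim X^\bt+1$. At $\lambda=0$, the operator $\mathsf M=e^{2\pi iH}$ has a block of size $d+1$. Hence $X^\bt=X$, and $\bt(0)$ is a central element $\zeta$ of $G$.

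\emph{Step 3: the element $\bt$ for generic $\lambda$.}
Write $\bt=\zeta e^{2\pi i\lambda'}$, where $\lambda'\to0$ as $\lambda\to0$. By \eqref{nf} and Step 1, the lists $(e^{2\pi i\nu(\lambda')})_\nu$ and $(e^{2\pi i\nu(\lambda)})_\nu$, with $\nu\in W_G\varpi$, agree up to order and a common factor. Since $\sum\nu=0$, the lists $(\nu(\lambda'))$ and $(\nu(\lambda))$ agree up to order.

For each permutation this is a linear condition on $(\lambda,\lambda')$. So if $\lambda$ avoids finitely many proper subspaces, then $\lambda'=\delta\lambda$ for a linear automorphism $\delta$ that permutes $W_G\varpi$.

If $r=2$, this orbit is the vertex set of a cube or a cross-polytope, and $\delta\in W_G$. If $r=1$, then $\delta$ preserves the form $\sum\nu^2$, and hence the shortest differences of weights, which are the roots. So modulo $W_G$, the map $\delta$ is a diagram automorphism fixing $p$. Such an automorphism acts on $V$, preserves $B_+$ and each $I_m$, and satisfies $g_{\beta_m}(\delta\bt)=\delta g_{\beta_m}(\bt)\delta^{-1}$. Replacing $(\kappa,\bt)$ by $(\kappa\delta,\delta^{-1}\bt)$ therefore preserves \eqref{nf}, with $\kappa$ now in $\hG\rtimes\langle\delta\rangle$.

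There are finitely many possible $\delta$. So we may assume that $\bt=\zeta e^{2\pi i\lambda}$ along a sequence of generic $\lambda$ tending to $0$.

\emph{Step 4: comparison with cohomology.}
The element $\zeta$ acts on the exceptional bundle $E_b$ by a scalar $\zeta_b$. Composing $\iota_\bt$ with the equivariant Chern character gives a map
\[
J_\lambda:V\to H_T^\bullet(X)|_\lambda=V,\qquad g_b(\bt)\sv\mapsto\zeta_b\Ch_\lambda(E_b).
\]
It is continuous in $\lambda$ and invertible near $\lambda=0$. By Step 1 and \eqref{nf}, the operator $J_\lambda\kappa^{-1}$ commutes with $\mathsf M$ up to a scalar. Taking determinants shows that this scalar is a root of unity of order dividing $\dim V$. The eigenvalues of $\mathsf M$ are close to $1$, so the scalar is $1$.

For generic $\lambda$ the spectrum of $\mathsf M$ is simple, so $J_\lambda\kappa^{-1}$ commutes with all cup products. In the limit $\lambda=0$ it is therefore the cup product with an invertible class. Hence there is an invertible class $\varepsilon$ such that, at $\lambda=0$,
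\[
\mathsf D(E_b)\in\C^*\,\varepsilon\cup\kappa g_b(\zeta)\sv\qquad\text{for all }b .
\]
The vector $\kappa\sv$ spans the line fixed by $B_0$. Apply \eqref{flags} on a half-plane containing $0\le\theta<\theta_0$. By Lemma \ref{walls}(2), that line corresponds to the solutions of fastest decay along $\arg z=\pi$. By Theorem \ref{gammaI} it is spanned by $\mathsf D(\cO)$. This class is invertible, so the case $b=1$ shows that $\varepsilon$ is a scalar.

\emph{Step 5: conclusion.}
Every root is a difference of two weights of $V$, so an admissible line avoids the walls. The sector of $Z_{\rm right}$ is $\pi-\phi\le\theta\le2\pi-\phi$. Its boundary rays carry the subgroups $B_m$ and $B_{m+rh}$, with $m$ as in the theorem.

By Lemma \ref{walls}(3), the columns of $Z_{\rm right}$ are the vectors $\Phi f_j$. This remains true when eigenvalues coalesce, since the leading asymptotics on a closed half-plane determine a solution. By \eqref{flags}, the columns of $C$ span the weight lines of the torus $B_m\cap B_{m+rh}$.

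Now $\beta_{m+rh}=\beta_m\Delta$. By \eqref{nf} and \eqref{frame}, these lines are spanned by the vectors $\kappa g_{\beta_m\sigma_u}(\zeta)\sv$, $u\in W^p$. By Step 4, the columns of $C$ are therefore $c_j\mathsf D(E_j)$, where $c_j\in\C^*$ and $(E_j)$ is $\fE(\beta_m)$ in some order.

By \cite[Proposition 5.7 and the proof of Corollary 5.8]{CDG}, we have $(S^{-1})_{jk}=c_jc_k\chi(E_j,E_k)$. The diagonal gives $c_j=\pm1$, and we absorb these signs into the $f_j$. In the lexicographical order $S$ is upper triangular. By Theorem \ref{A}(1) and (2), this order then refines the Bruhat order, so $(E_j)$ is an exceptional collection.
\end{proof}

\subsection{Entries and quasi-periodicity of the Stokes matrices}

\begin{proof}[Proof of Corollary \ref{C}]
By \eqref{frame} with $a=\beta_m$, the matrix $S^{-1}$ is obtained from $(\sv^*\dot u^{-1}n\dot w\sv)_{u,w}$ by taking dimensions. So $S$ is obtained in the same way from $n^{-1}$.

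On functions of weight $u\omega-w\omega$, inversion in $N$ acts as $(-1)^{\ell(w)-\ell(u)}$ times the involution induced by the anti-automorphism that fixes the Chevalley generators. This involution preserves the dual canonical basis. So Theorem \ref{kkop}(e) gives the first two claims.

Equal canonical coordinates have vanishing Stokes entries in both orders \cite[\S2.5]{CDG}. The corresponding elements of $W^p$ are thus incomparable, and the bundles are completely orthogonal by Theorem \ref{A}. The last claim follows from $\beta_{m-2r}=\gamma^{-1}\beta_m$.
\end{proof}

\section{The flag threefold}\label{s5}

\begin{proof}[Proof of Proposition \ref{D}]
Let $X\subset\mathbb P^2\times\mathbb P^2$ be the flag threefold. Write $t=t_1H_1+t_2H_2$ and $q_j=e^{t_j}$. The small quantum ring has the relations
\[
H_1^2-H_1H_2+H_2^2=q_1+q_2,\qquad H_j^3=q_j(H_1+H_2).
\]
It is semisimple for $q_1+q_2\ne0$. The eigenvalues of $\cU=2(H_1+H_2)$ are the six branches of
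\[
u(t)=2e^{t_1/2}\big(1+e^{(t_2-t_1)/3}\big)^{3/2}=2e^{t_1/2}+3e^{t_1/6+t_2/3}(1+o(1)),\qquad\operatorname{Re}(t_2-t_1)\to-\infty .
\]
In this limit they form two small, nearly equilateral triangles centred at $\pm2e^{t_1/2}$.

Take $\phi=3\pi/2$. The column of $Z_{\rm right}$ attached to a simple eigenvalue $u$ is a Laplace integral along $u+\mathbb R_{\ge0}$. Its coordinates with respect to $Z_{\rm top}$ stay constant as long as no other eigenvalue meets this ray \cite[\S\S2.5--2.6]{GGI}. By Theorem \ref{gammaI}, the column attached to $u(0)=4\sqrt2$ is proportional to $Z_{\rm top}\mathsf D(\cO)$.

Move from $t=0$ to $(0,-k)$, with $k\gg0$, along the real axis. Throughout, $u(t)$ remains the spectral radius. Then let the imaginary part of $t$ vary in the convex region
\[
|\operatorname{Im}t_1|\le\pi,\qquad|\operatorname{Im}(t_1/6+t_2/3)|\le3\pi/4 .
\]
The ray from $u(t)$ misses the other triangle. It also misses the other two vertices of its own triangle, because their directions from $u(t)$ are $\operatorname{Im}(t_1/6+t_2/3)\pm5\pi/6+o(1)$. So on the whole region, the column attached to $u(t)$ is proportional to $Z_{\rm top}\mathsf D(\cO)$.

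Now let $t=(-\pi i,\,-k-3\pi i/2)$. No two eigenvalues lie on a horizontal line, so $\phi$ is admissible. The three points $t$, $t+2\pi i(0,2)$ and $t+2\pi i(1,0)$ lie in the region. For any line bundle $L$ we have
\[
Z_{\rm top}(z,t+2\pi ic_1(L))\,\mathsf D(\cO)=Z_{\rm top}(z,t)\,\mathsf D(L).
\]
Hence any collection that realizes the data at $t$ contains objects of classes $\pm[\cO]$, $\pm[\cO(0,2)]$ and $\pm[\cO(1,0)]$. The formula $\chi(\cO(a,b))=\frac12(a+1)(b+1)(a+b+2)$ gives
\[
\chi(\cO,\cO(0,2))\cdot\chi(\cO(0,2),\cO(1,0))\cdot\chi(\cO,\cO(1,0))=6\cdot(-1)\cdot3<0 .
\]
This product does not depend on the signs. But all Euler pairings in a strong collection are nonnegative.
\end{proof}

\begin{thebibliography}{HKLS2}
\bibitem[Bo]{Bo} P. Boalch, \emph{$G$-bundles, isomonodromy, and quantum Weyl groups}, IMRN (2002).
\bibitem[B\"o]{Boe} C. B\"ohning, \emph{Derived categories of coherent sheaves on rational homogeneous manifolds}, Doc. Math. 11 (2006).
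\bibitem[BP]{BP} A. Bondal, A. Polishchuk, \emph{Homological properties of associative algebras: the method of helices}, Izv. Math. 42 (1994).
\bibitem[BS]{BS} T. Bridgeland, D. Stern, \emph{Helices on del Pezzo surfaces and tilting Calabi--Yau algebras}, Adv. Math. 224 (2010).
\bibitem[Cha]{Cha} V. Chari, \emph{On the fermionic formula and the Kirillov--Reshetikhin conjecture}, IMRN (2001).
\bibitem[CP]{CP} V. Chari, A. Pressley, \emph{Yangians: their representations and characters}, Acta Appl. Math. 44 (1996).
\bibitem[CL]{CL} D. Cheong, C. Li, \emph{On the conjecture $\mathcal O$ of GGI for $G/P$}, Adv. Math. 306 (2017).
\bibitem[Cho]{Cho} C. H. Chow, \emph{Gamma conjecture I for flag varieties}, arXiv:2501.13221.
\bibitem[CDG]{CDG} G. Cotti, B. Dubrovin, D. Guzzetti, \emph{Helix structures in quantum cohomology of Fano varieties}, arXiv:1811.09235.
\bibitem[CV]{CV} G. Cotti, A. Varchenko, \emph{On the Satake correspondence for the equivariant quantum differential equations and qKZ difference equations of Grassmannians}, arXiv:2409.09657.
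\bibitem[Du]{Du} B. Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proc. ICM Berlin (1998).
\bibitem[FM]{FM} D. Faenzi, L. Manivel, \emph{On the derived category of the Cayley plane II}, Proc. AMS 143 (2015).
\bibitem[FZ]{FZ} S. Fomin, A. Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. AMS 12 (1999).
\bibitem[Fo]{Fo} A. Fonarev, \emph{Full exceptional collections on Lagrangian Grassmannians}, IMRN (2022).
\bibitem[FO]{FO} R. Fujita, S.-j. Oh, \emph{Q-data and representation theory of untwisted quantum affine algebras}, Comm. Math. Phys. 384 (2021).
\bibitem[GGI]{GGI} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem[GTL]{GTL} S. Gautam, V. Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. AMS 29 (2016).
\bibitem[GLS]{GLS} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Cluster structures on quantum coordinate rings}, Selecta Math. 19 (2013).
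\bibitem[GM]{GM} V. Golyshev, L. Manivel, \emph{Quantum cohomology and the Satake isomorphism}, arXiv:1106.3120.
\bibitem[GH]{GH} M. Guest, N.-K. Ho, \emph{Kostant, Steinberg, and the Stokes matrices of the tt*-Toda equations}, Selecta Math. 25 (2019).
\bibitem[HL]{HL} D. Hernandez, B. Leclerc, \emph{Quantum Grothendieck rings and derived Hall algebras}, J. reine angew. Math. 701 (2015).
\bibitem[HKLS]{HKLS} J. Hu, H.-Z. Ke, C. Li, Z. Su, \emph{Gamma conjecture II via global Gamma-I}, arXiv:2606.07418.
\bibitem[HKLS2]{HKLS2} J. Hu, H.-Z. Ke, C. Li, J. Song, \emph{Gamma conjectures for Milnor hypersurfaces}, arXiv:2610.31150.
\bibitem[HK]{HK} X. Hu, H.-Z. Ke, \emph{Gamma conjecture II for quadrics}, Adv. Math. (2023).
\bibitem[Ka]{Ka} M. Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. 92 (1988).
\bibitem[K1]{K1} M. Kashiwara, M. Kim, S.-j. Oh, E. Park, \emph{PBW theory for quantum affine algebras}, J. Eur. Math. Soc. 26 (2024).
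\bibitem[K2]{K2} M. Kashiwara, M. Kim, S.-j. Oh, E. Park, \emph{Braid symmetries on bosonic extensions}, arXiv:2408.07312.
\bibitem[K3]{K3} M. Kashiwara, M. Kim, S.-j. Oh, E. Park, \emph{Monoidal categorification and quantum affine algebras III}, arXiv:2509.14552.
\bibitem[Ko]{Ko} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).
\bibitem[KP]{KP} A. Kuznetsov, A. Polishchuk, \emph{Exceptional collections on isotropic Grassmannians}, J. Eur. Math. Soc. 18 (2016).
\bibitem[LT]{LT} T. Lam, N. Templier, \emph{The mirror conjecture for minuscule flag varieties}, arXiv:1705.00758.
\bibitem[MRV]{MRV} D. Masoero, A. Raimondo, D. Valeri, \emph{Bethe Ansatz and the spectral theory of affine Lie algebra-valued connections I}, Comm. Math. Phys. 344 (2016).
\bibitem[Mi]{Mi} L. Mihalcea, \emph{On equivariant quantum cohomology of homogeneous spaces: Chevalley formulae and algorithms}, Duke Math. J. 140 (2007).
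\bibitem[SvdK]{SvdK} A. Samokhin, W. van der Kallen, \emph{Highest weight category structures on $\mathrm{rep}(B)$ and full exceptional collections on generalized flag varieties over $\mathbb Z$}, arXiv:2407.13653.
\bibitem[SW]{SW} L. Shen, D. Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma 9 (2021).
\bibitem[Sh]{Sh} F. Sheng, \emph{Proof of the refined Dubrovin conjecture for the Lagrangian Grassmanian $LG(2,4)$}, arXiv:2409.03590.
\bibitem[Sp]{Sp} T. A. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).
\end{thebibliography}
\end{document}
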